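\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\loc}{loc}
\newcommand{\bpr}{\noindent\textbf{Proof: }}
\newcommand{\pfof}[1]{\noindent\textbf{Proof of #1: }}
\newcommand{\epr}{\qed\medskip}

\begin{document}

\title{The Hasse principle for base loci of\\ partially split pencils of quadrics in $\PP^5$}
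\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth intersection of two quadrics in $\PP^n$ over a number field is expected to satisfy the Hasse principle when $n\geq5$, and only the case $n=5$ remains open. We prove this case over $\Q$ whenever the discriminant of the pencil is a product of two linear and two quadratic factors. In particular, the Hasse principle holds for every nonsingular pair of diagonal quadratic forms in six variables. The proof fibres the threefold in Kummer surfaces in two different ways and uses the recent $2$-converse theorem for elliptic curves over $\Q$. Neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Q_1,Q_2$ be quadratic forms on a $\Q$-vector space $V$ of dimension $N$, and let $X\subset\PP^{N-1}$ be the base locus of the pencil they span. We take $Q_1$ non-degenerate, write $M_1,M_2$ for the Gram matrices, and put
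$$f(x)=\det(xM_1-M_2)/\det M_1 .$$
We assume throughout that $f$ has no repeated root, so that $X$ is smooth. When $N=6$, Wang \cite{Wang} showed that the lines on $X$ form a torsor under the Jacobian of the genus two curve $y^2=-\det(M_1)f(x)$. This paper is about the rational points of $X$ itself.

The answer depends on $N$. For $N=5$ the Hasse principle can fail \cite{BSD}. For $N\geq6$ it is conjectured to hold over every number field. This was proved by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD} for $N\geq9$, by Heath-Brown \cite{HB} for $N=8$, and recently by Wei \cite{Wei} for $N=7$. For $N=6$ it is known when $X$ contains suitable curves, for instance a conic or, over every completion, a line; see \cite{CT} for these results of Salberger, Iyer--Parimala and Colliot-Th\'el\`ene. The general results for $N=6$ are conditional. Wittenberg \cite{Wit} assumes Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups of elliptic curves. Morgan and Skorobogatov \cite{MS} assume finiteness for Jacobians of genus two curves. Our main result is the following.

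\begin{theorem}\label{thm:main}
Let $N=6$. Suppose $f$ is a product of two linear and two quadratic polynomials over $\Q$, the latter not necessarily irreducible. If $X$ has a point over every completion of $\Q$, then $X(\Q)$ is non-empty and dense in $\prod_vX(\Q_v)$.
\end{theorem}

Equivalently, the theorem applies when both forms have the shape
$$c_1x_1^2+c_2x_2^2+q(x_3,x_4)+q'(x_5,x_6).$$
There is no further condition on the coefficients. Together with the results for $N\geq7$, this settles the diagonal case over $\Q$.

\begin{cor}\label{cor:diag}
Let $N\geq6$ and let $a_i,b_i\in\Q$ satisfy $a_ib_j\neq a_jb_i$ for $i\neq j$. If the system
$$a_1x_1^2+\cdots+a_Nx_N^2=b_1x_1^2+\cdots+b_Nx_N^2=0$$
has a non-zero solution in $\mathbb R$ and in every $\Q_p$, then it has one in $\Q$.
\end{cor}

In the first half of the paper we only assume that $N=6$ and that $f$ has a cubic factor. Then $X$ is given by $\Phi_A(u)=\Phi_B(u')$, where $\Phi_A,\Phi_B:\Q^3\to\Q^2$ are pairs of ternary forms. For $z\in\Q^2$ outside six lines, the equations $\Phi_A(\xi)=s^2z$ and $\Phi_B(\xi)=s^2z$ define genus one curves $Y_A(z)$ and $Y_B(z)$ in $\PP^3$. The fibre of $X\dashrightarrow\PP^1$ above $[z]$ is birational to the Kummer surface $(Y_A(z)\times Y_B(z))/\pm1$.

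\begin{theorem}\label{thm:cubic}
Let $N=6$ and suppose $f$ has a cubic factor. If there is a $z$ for which $Y_A(z)$ and $Y_B(z)$ are smooth and everywhere locally soluble, then $X(\Q)\neq\emptyset$.
\end{theorem}

Finding such a $z$ is a problem about two conic bundles with six degenerate fibres in total, and one would normally appeal to Schinzel's hypothesis. In the second half of the paper we avoid this. The polynomial in Theorem \ref{thm:main} is a product of two cubics in two ways. We first find a rational point on a twist of $X$ by a well-chosen prime, and then remove the twist in two steps, one for each factorization.

Besides standard facts about descent, duality and the distribution of primes, we use two results. The first is from preprints of OpenAI, and we take it as a black box.

\begin{theorem}[{\cite{OA1}; \cite[Corollary 1.3(ii)]{CS26}}]\label{thm:converse}
Let $E$ be an elliptic curve over $\Q$. If the $2^\infty$-Selmer group of $E$ has corank at most $1$, then $\Sha(E)$ is finite. Consequently, if $\dim\Sel_2(E)\leq\dim E(\Q)[2]+1$, then $\Sha(E)[2]=0$.
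\end{theorem}

For Theorem \ref{thm:main} we need this only when $E(\Q)[2]\neq0$, the case treated in \cite{OA2}. The second result is due to Colliot-Th\'el\`ene and Skorobogatov.

\begin{theorem}[{\cite[Th\'eor\`eme 1]{CS92}}]\label{thm:WA}
A smooth intersection of two quadrics in $\PP^5$ over a number field which has a rational point satisfies weak approximation.
\end{theorem}

The idea of making two Selmer groups small by one common twist is due to Swinnerton-Dyer \cite{SD}. It was applied to Kummer surfaces by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov \cite{HS} and Harpaz \cite{Harpaz}, who all use primes of multiplicative reduction. Kummer surfaces were brought to bear on intersections of two quadrics in \cite{MS}. Our comparisons of Selmer groups follow \cite{MR,KMR}. The closest earlier work is \cite{CS26}, where Theorem \ref{thm:converse} is used to prove the Hasse principle, with the Brauer--Manin obstruction, for certain families of Kummer surfaces and quartic del Pezzo surfaces. Those families are subject to conditions on the coefficients. Here we create as many multiplicative primes as we need by weak approximation on a twist of $X$, so no such condition arises. This step and the passage between the two factorizations are the new ingredients.

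We do not prove the Hasse principle for a general sextic $f$, nor over number fields other than $\Q$.

\section{Pencil with a Cubic Factor}\label{sec:cubic}

Let $b_1,b_2$ be the bilinear forms of $Q_1,Q_2$. As in \cite{Wang}, let $T$ be the self-adjoint operator with $b_2(v,w)=b_1(v,Tw)$. Its characteristic polynomial is $f$. A factorization of $f$ splits $V$ into $T$-stable summands, which are orthogonal for both forms.

Let $g$ be a monic factor of $f$ and put $L=\Q[x]/g=\Q[\theta]$. The corresponding summand can be identified with $L$ so that $T$ acts as $\theta$. Since $b_1(\xi,\eta)=b_1(\xi\eta,1)$, there is a $\delta\in L^\times$ such that the pair $(Q_1,Q_2)$ restricts to
\begin{equation}\label{eq:block}
\Phi(\xi)=\left(\Tr\frac{\delta\xi^2}{g'(\theta)},\ \Tr\frac{\theta\delta\xi^2}{g'(\theta)}\right).
\end{equation}
We call $(L,\theta,\delta)$ a \textbf{block}. Multiplying $\Phi$ by a scalar multiplies $\delta$ by that scalar. We will use Euler's identity: $\Tr(\theta^j/g'(\theta))$ is $0$ for $0\le j<\deg g-1$ and $1$ for $j=\deg g-1$.

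For a pair $z=(a,b)$ we write
$$z(\theta)=b-\theta a,\qquad g(z)=\Nm(z(\theta)),$$
and we define $f(z)$ in the same way. Thus $f(z)$ is the product of $z(\theta)$ over all roots $\theta$ of $f$.

\subsection{One block}

Fix a block of dimension $3$. Let $\theta_1,\theta_2,\theta_3$ be the roots of $g$. For a field $k\supset\Q$ put
$$H(k)=\ker\big(\Nm:(L\otimes k)^\times/(L\otimes k)^{\times2}\to k^\times/k^{\times2}\big).$$
The class $\gamma=\delta\Nm(\delta)$ lies in $H(\Q)$. It does not change when $\Phi$ is multiplied by a scalar.

\subsubsection*{The elliptic curve $E(z)$}

Let $z=(a,b)\in k^2$ with $g(z)\neq0$. Let $e\in L\otimes k$ have conjugates
$$e_i=-\Nm(\delta)(b\theta_i+a\theta_j\theta_l),\qquad\{i,j,l\}=\{1,2,3\}.$$
Then
\begin{equation}\label{eq:diff}
e_i-e_j=-\Nm(\delta)(\theta_i-\theta_j)\,z(\theta_l).
\end{equation}
So $h(x)=\prod(x-e_i)$ is separable, and $E(z):y^2=h(x)$ is an elliptic curve. Its quadratic twist by $d$ is $E(dz)$.

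The usual $2$-descent identifies $H^1(k,E(z)[2])$ with $H(k)$, and the Kummer map sends $(x,y)$ to $x-e$. By Euler's identity, the $2$-covering with class $\alpha\in H(k)$ is the curve
\begin{equation}\label{eq:cover}
\Tr\frac{\alpha\xi^2}{h'(e)}=0,\qquad \Tr\frac{e\alpha\xi^2}{h'(e)}=-s^2
\end{equation}
in $\PP^3$. By \eqref{eq:diff} we have $h'(e)=\Nm(\delta)^2g'(\theta)g(z)/z(\theta)$. Hence the first equation defines the smooth conic
$$\Gamma_\alpha(z):\quad\Tr\frac{\alpha z(\theta)\xi^2}{g'(\theta)}=0 .$$
This conic does not change when $z$ is scaled. It has a $k$-point whenever $\alpha$ lies in the Kummer image. We write $\Gamma(z)=\Gamma_\gamma(z)$. Its equation is $bQ_1=aQ_2$.

\begin{lemma}\label{lem:cover}
The curve $Y(z):\Phi(\xi)=s^2z$ is the $2$-covering of $E(z)$ with class $\gamma$.
\end{lemma}

\bpr For $\alpha=\gamma$, the first equation in \eqref{eq:cover} says that $\Phi(\xi)=rz$ for some $r$. Write $g=x^3-s_1x^2+s_2x-s_3$. Then $\theta_j\theta_l=\theta_i^2-s_1\theta_i+s_2$, which gives
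$$e\,z(\theta)=-\Nm(\delta)\big((b^2-abs_1)\theta+abs_2-a^2s_3\big).$$
The left side of the second equation is therefore
$$-\frac{(b^2-abs_1)Q_2(\xi)+(abs_2-a^2s_3)Q_1(\xi)}{g(z)}=-r .$$
So the second equation says $r=s^2$.\epr

For a place $v$, let $W_v(z)\subset H(\Q_v)$ be the Kummer image of $E(z)(\Q_v)$. Thus $Y(z)(\Q_v)\neq\emptyset$ if and only if $\gamma\in W_v(z)$. In that case there is a point with $s\neq0$, because the local points are Zariski dense. By the implicit function theorem, local solubility of $Y(z)$ or of $\Gamma(z)$ is an open condition on $z$. The local Tate pairing on $H(\Q_v)$ does not depend on $z$, and $W_v(z)$ is its own orthogonal complement.

\subsubsection*{Local conditions}

Let $S$ be a finite set of places containing $2$ and $\infty$. We assume that, outside $S$, the roots of $g$ are integral, their differences are units, and $\delta$ is a unit. For $p\notin S$ let $U_p\subset H(\Q_p)$ be the group of unramified classes, that is, those with even valuations. It contains $\gamma$.

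Let $z\in\Z_p^2$ be primitive with $g(z)\neq0$, and put $n=v_p(g(z))$. At most one of the $z(\theta_i)$ is a non-unit. If $n>0$, the corresponding root therefore lies in $\Z_p$, and $a$ is a unit. We call this root the \textbf{root at $p$} and number it $\theta_3$. Write $L\otimes\Q_p=\Q_p\times L'$ and $\alpha=(\alpha_3,\alpha')$ accordingly, and put
$$C_p=\{\alpha\in U_p\mid\alpha_3\text{ is a square}\}.$$
Since $\alpha_3=\Nm(\alpha')$ modulo squares, $C_p$ has index $2$ in $U_p$.

\begin{lemma}\label{lem:local}
Let $p\notin S$ and let $z\in\Z_p^2$ be primitive with $g(z)\neq0$.
\begin{enumerate}
\item If $n=0$, then $W_p(dz)=U_p$ for all $d\in\Z_p^\times$. If $n$ is even, this holds for some $d\in\Z_p^\times$.
\item Let $n$ be odd. The two groups $W_p(dz)$, for $d\in\Z_p^\times/\Z_p^{\times2}$, are distinct. Each contains $C_p$ with index $2$, meets $U_p$ in $C_p$, and consists of classes with $v_p(\alpha_3)$ even.
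\item Let $n$ be odd and $\alpha\in U_p$. Then $\Gamma_\alpha(z)(\Q_p)\neq\emptyset$ if and only if $\alpha\in C_p$.
\item For any $n$, the intersection $W_p(pz)\cap U_p$ is trivial.
\end{enumerate}
\end{lemma}

\bpr Both $W_p(z)$ and $U_p$ have the same order as $E(z)(\Q_p)[2]$. Every class in $W_p(z)$ comes from a point $(x,y)$ with $y\neq0$. If $n=0$, the curve has good reduction and $W_p(z)=U_p$.

Suppose $n>0$. Put $m=(e_1+e_2)/2$, $r=(e_1-e_2)/2$ and $c=m-e_3$. By \eqref{eq:diff}, $v_p(r)=n$ and $c\in\Z_p^\times$. Replacing $z$ by $dz$ replaces $c$ by $dc$. If $x$ is not integral, the point has trivial class. If $x$ is integral and $x\not\equiv m\pmod p$, then $\alpha'$ is a unit with square norm, so $\alpha\in C_p$. If $x\equiv m\pmod p$, then $\alpha_3=c$ modulo squares.

If $c$ is a square, $W_p(z)$ is thus contained in $\{\alpha\mid\alpha_3\text{ is a square}\}$. This group has order $4$ or $2$ according as $L'$ is split or not, so it equals $W_p(z)$. It meets $U_p$ in $C_p$.

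Suppose $c$ is not a square and $x\equiv m\pmod p$. Then $(x-m)^2-r^2$ is $c$ times a square, which forces $v_p(x-m)\geq n$. One of $x-m\pm r$ then has valuation exactly $n$, and their product has even valuation. So both valuations are congruent to $n$ modulo $2$. For $n$ even this gives $W_p(z)\subset U_p$, and hence equality. For $n$ odd it gives $W_p(z)\cap U_p\subset C_p$. The kernel of $\alpha\mapsto\alpha_3$ on $W_p(z)$ has index at most $2$ and lies in $C_p$. Comparing orders, the kernel equals $C_p$ and some class has $\alpha_3=c$. This proves (1) and (2).

For (3), represent $\alpha$ by a unit. The form defining $\Gamma_\alpha(z)$ is the sum of a unary form of odd valuation and a unimodular binary form $\psi$ on $L'$. It is isotropic if and only if $-\det\psi$ is a square. For $i=1,2$ we have $z(\theta_i)\equiv a(\theta_3-\theta_i)\pmod p$. Hence, modulo squares,
$$\det\psi=(\theta_1-\theta_2)^2\,\Nm(\alpha')\,\frac{z(\theta_1)z(\theta_2)}{g'(\theta_1)g'(\theta_2)}=-\Nm(\alpha')=-\alpha_3 .$$

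For (4), the roots $e_i$ of $E(pz)$ are divisible by $p$. A point with $v_p(x)\leq0$ has trivial class. If $v_p(x)>0$ and the class is unramified, then $p^2$ divides every $x-e_i$, and so every $e_i-e_j$. This contradicts \eqref{eq:diff}.\epr

Now let $z\in\Q^2$ with $g(z)\neq0$. We call $p\notin S$ a \textbf{switch} for $z$ if $n$ is odd for the primitive multiples of $z$ in $\Z_p^2$. The root at $p$ determines a field factor $F$ of $L$ and a degree one prime of $F$ above $p$. We say that the switch \textbf{belongs to} $F$. We write $\chi_p=\pm1$ for the quadratic character of $\gamma$ at this prime. By Lemma \ref{lem:local}, the conic $\Gamma(z)$ is soluble at a prime $p\notin S$ unless $p$ is a switch with $\chi_p=-1$.

\begin{lemma}\label{lem:recip}
Let $z\in\Q^2$ be primitive at every prime outside $S$, with $g(z)\neq0$. Suppose $Y(z)(\Q_v)\neq\emptyset$ for all $v\in S$. Then for each field factor $F$ of $L$, the product of $\chi_p$ over the switches belonging to $F$ is $1$.
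\end{lemma}

\bpr Let $\theta_F,\gamma_F$ be the components in $F$, and write $g=(x-\theta_F)g_0$ over $F$. The form $Q_2-\theta_FQ_1$ on $L\otimes F$ has rank $2$. Modulo its radical it is the form $\Tr(\delta\xi^2/g_0'(\theta))$ on $F[x]/g_0$, whose determinant is $-\gamma_F$ modulo squares. So it is isometric to $\langle c,-c\gamma_F\rangle$ for some $c\in F^\times$.

This form is unimodular outside $S$. Hence the Hilbert symbol $(\gamma_F,c)$ is trivial at every place of $F$ not above $S$. By hypothesis the form represents $z(\theta_F)$ at every place above $S$, so $(\gamma_F,z(\theta_F))=(\gamma_F,c)$ there. The product formula now shows that the symbols $(\gamma_F,z(\theta_F))$ at the places not above $S$ have product $1$. This is the assertion.\epr

\subsection{Two blocks}

Now let $N=6$ and $f=g_Ag_B$ with both factors cubic. Let $A$ be the block of $g_A$. Let $B$ be the block of $g_B$ with both forms negated, so that
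$$X:\quad\Phi_A(u)=\Phi_B(u').$$
Let $S$ be a finite set of places containing $2$ and $\infty$. We assume that, outside $S$, all six roots of $f$ are integral, their differences are units, and $\delta_A,\delta_B$ are units. If $z$ is primitive at $p\notin S$, then $p$ divides at most one of $g_A(z)$ and $g_B(z)$.

Call $p\notin S$ \textbf{neutral} if $\gamma_A$ and $\gamma_B$ are both trivial over $\Q_p$. The \textbf{content} of $z=(a,b)$ at $p$ is $\min(v_p(a),v_p(b))$. A pair $z\in\Q^2$ with $f(z)\neq0$ is \textbf{$S$-admissible} if:
\begin{itemize}
\item[(A1)] $Y_A(z)$ and $Y_B(z)$ have $\Q_v$-points for all $v\in S$;
\item[(A2)] $\Gamma_A(z)$ and $\Gamma_B(z)$ have $\Q_p$-points for all $p\notin S$;
\item[(A3)] every $p\notin S$ at which $z$ has odd content is neutral.
\end{itemize}

\begin{lemma}\label{lem:units}
Let $p\notin S$. Suppose $Y_A(dz)$ and $Y_B(d'z)$ have $\Q_p$-points for some $d,d'\in\Z_p^\times$. Then (A2) and (A3) hold at $p$.
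\end{lemma}

\bpr The curves map to the conics, which gives (A2). Lemma \ref{lem:local}(4) gives (A3).\epr

In view of this lemma, Theorem \ref{thm:cubic} is a special case of the following statement.

\begin{theorem}\label{thm:admissible}
If there is an $S$-admissible pair, then $X(\Q)\neq\emptyset$.
\end{theorem}

We call an $S$-admissible pair $z$ \textbf{prepared} if it is primitive at every prime outside $S$ and, for each of the two blocks:
\begin{itemize}
\item[(P1)] every $\alpha\in H(\Q)$ which is unramified outside $S$ and not in $\langle\gamma\rangle$ lies outside $C_p$ for some switch $p$;
\item[(P2)] every field factor of $L$ has a switch belonging to it.
\end{itemize}
For a prepared $z$, let $\Sigma$ be the set of primes outside $S$ dividing $f(z)$. Given classes $d_p\in\Z_p^\times/\Z_p^{\times2}$ for $p\in\Sigma$, we attach to each block the finite group
$$\cL=\left\{\alpha\in H(\Q)\ \middle|\ \begin{array}{ll}\alpha\in W_v(z)&\text{for }v\in S,\\ \alpha\in W_p(d_pz)&\text{for }p\in\Sigma,\\ \alpha\in U_p&\text{for all other }p\end{array}\right\}.$$
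The proof of Theorem \ref{thm:admissible} is divided into three propositions.

\begin{proposition}\label{prop:prepare}
If there is an $S$-admissible pair, then after enlarging $S$ there is a prepared pair.
\end{proposition}

\begin{proposition}\label{prop:switch}
Let $z$ be prepared. The classes $d_p$ can be chosen so that the following holds for both blocks.
\begin{enumerate}
\item If $L$ is a field or $L=\Q^3$, then $\cL=\langle\gamma\rangle$.
\item If $L=\Q\times K$ with $K$ a field, then $\cL=\langle\gamma,\beta\rangle$ for some class $\beta$. Moreover, the block has a switch $w$, split in $K$, such that the component $\beta_K$ has odd valuation at exactly one of the two primes above $w$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:prime}
Let $z$ be prepared. There is a prime $\ell$ such that, for both blocks, $\gamma\in\Sel_2(E(\ell z))$ and
$$\dim\Sel_2(E(\ell z))\leq\dim E(\ell z)(\Q)[2]+1 .$$
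\end{proposition}

\pfof{Theorem \ref{thm:admissible}} Take $z$ and $\ell$ from Propositions \ref{prop:prepare} and \ref{prop:prime}. By Theorem \ref{thm:converse} and Lemma \ref{lem:cover}, the curves $Y_A(\ell z)$ and $Y_B(\ell z)$ have rational points $(\xi,s)$ and $(\xi',s')$. If $s=0$, then $(\xi,0)$ is a point of $X$, and similarly if $s'=0$. Otherwise $(\xi/s,\xi'/s')$ is a point of $X$.\epr

\subsubsection*{Inserting switches}

\pfof{Proposition \ref{prop:prepare}} Let $z$ be $S$-admissible. Choose a finite set $P$ of neutral primes such that every neutral prime has the same image in $\prod_{v\in S}\Q_v^\times/\Q_v^{\times2}$ as some member of $P$. We will produce a pair that is prepared for $S'=S\cup P$.

By (A1), (A2) and the Hasse--Minkowski theorem, both conics have infinitely many rational points. At most four points of each conic satisfy $\Phi=0$. So there are rational vectors $\xi_A,\xi_B$ and scalars $\mu_A,\mu_B\in\Q^\times$ with $\Phi_A(\xi_A)=\mu_Az$ and $\Phi_B(\xi_B)=\mu_Bz$. The smooth intersection of two quadrics
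$$X^\mu:\quad\mu_A^{-1}\Phi_A(u)=\mu_B^{-1}\Phi_B(u')$$
therefore has a rational point, at which both sides equal $z$. Let $R$ consist of $S'$ and the primes at which $\mu_A$ or $\mu_B$ is not a unit.

Fix one of the blocks. We claim that if $\alpha\in H(\Q)$ satisfies $\alpha_F\in\{1,\gamma_F\}$ for every field factor $F$, then $\alpha\in\langle\gamma\rangle$. This is clear if $L$ is a field. If $L=\Q\times K$, it holds because a class is determined by its component in $K$. Suppose $L=\Q^3$ and $\alpha\neq1$. The three components of $\alpha$ have trivial product, so at least two are non-trivial. These two agree with the components of $\gamma$, and then so does the third.

Only finitely many $\alpha\in H(\Q)$ are unramified outside $S'$. For each such $\alpha\notin\langle\gamma\rangle$, choose $F$ with $\alpha_F\notin\{1,\gamma_F\}$. By Chebotarev's theorem, $F$ has infinitely many degree one primes at which $\gamma_F$ is a square and $\alpha_F$ is not. Choose one of them. For each factor $F$, also choose a degree one prime at which $\gamma_F$ is a square. Do this for both blocks, with all the chosen primes lying above distinct rational primes $w\notin R$.

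Each chosen prime gives a root $\theta_w\in\Z_w$ of $f$. Take a primitive $z_w\in\Z_w^2$ with $v_w(z_w(\theta_w))=1$. For the block containing $\theta_w$ we have $\gamma\in C_w$, and for the other block we have $n=0$. By Lemma \ref{lem:local}, both $Y_A(\mu_Az_w)$ and $Y_B(\mu_Bz_w)$ have $\Q_w$-points. So $z_w$ is the common value of the two sides at a $\Q_w$-point of $X^\mu$.

Apply Theorem \ref{thm:WA} to $X^\mu$, and scale the resulting vector by a suitable rational number. We obtain a rational solution whose common value $z'$ is close to $z$ at each place in $R$ and close to $z_w$ at each $w$. Conditions (A1)--(A3) hold for $z'$ at the places in $R$ because they are open. They hold at the other primes by Lemma \ref{lem:units}. So $z'$ is $S$-admissible. By the choice of the primes $w$, it satisfies (P1) and (P2) relative to $S'$.

It remains to remove the content. Write $z'=mz_0$, where $z_0$ is primitive outside $S$ and $m>0$ is a product of powers of primes outside $S$. By (A3), the primes occurring in $m$ to odd order are neutral. Replacing each by the corresponding member of $P$ gives a product $m'$ of primes in $P$ such that $m'/m$ is a square at all $v\in S$. Put $z''=m'z_0$. It is primitive outside $S'$, and it has the same conics and the same switches as $z'$. The curves $Y_A(z'')$ and $Y_B(z'')$ are soluble at $v\in S$, since $z''$ differs from $z'$ by a local square. They are soluble at $p\in P$, since $\gamma_A$ and $\gamma_B$ are trivial there. So $z''$ is prepared for $S'$.\epr

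\subsubsection*{Setting the switches}

We use global duality in the following form; see \cite[Theorem 2.3.4]{MRK}. Fix a prime $p$. For each $v\neq p$, fix a subgroup of $H(\Q_v)$ equal to its own orthogonal complement, and equal to $U_v$ for almost all $v$. Let $C\subset H(\Q_p)$ satisfy $C\subset C^\perp$. Consider the global classes that lie in the given subgroups for $v\neq p$ and in $C^\perp$ at $p$. Then
\begin{equation}\label{eq:PT}
\text{their image in $C^\perp/C$ has dimension }\tfrac12\dim(C^\perp/C).
\end{equation}

\pfof{Proposition \ref{prop:switch}} Each $p\in\Sigma$ divides exactly one of $g_A(z)$ and $g_B(z)$. For the other block, the condition at $p$ is $U_p$ whatever $d_p$ is. We may therefore treat each block separately.

If $p$ divides $g(z)$ to even order, choose $d_p$ with $W_p(d_pz)=U_p$. The remaining $d_p$ are indexed by the switches. By (A2) and Lemma \ref{lem:local}, we have $\gamma\in C_p$ at every switch. Together with (A1), this shows that $\gamma\in\cL$ for every choice.

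Fix a switch $p$ and the choices at all other switches. Let $W^+,W^-$ be the two possible conditions at $p$, and let $\cL^+,\cL^-$ be the resulting groups. Let $\cL^0$ be the group obtained by imposing the condition $C_p$ at $p$. We claim that one of $\cL^\pm$ equals $\cL^0$ and the other contains it with index $2$.

The group $C_p^\perp/C_p$ has order $4$. By Lemma \ref{lem:local}(2), its three subgroups of order $2$ are $W^+/C_p$, $W^-/C_p$ and $U_p/C_p$. The image in \eqref{eq:PT} is one of these. If it were $U_p/C_p$, there would be a global class $\alpha$ satisfying the conditions away from $p$ and lying in $U_p\setminus C_p$ at $p$. The conic $\Gamma_\alpha(z)$ would be soluble at every place other than $p$. By Lemma \ref{lem:local}(3) it would be insoluble at $p$. This contradicts Hilbert reciprocity, and the claim follows.

Now choose the $d_p$ so that $\cL$ is as small as possible. By the claim, every element of $\cL$ lies in $C_p$ at every switch $p$. In particular it is unramified outside $S$. So $\cL=\langle\gamma\rangle$ by (P1), which proves (1).

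If $L=\Q\times K$, take a switch $w$ belonging to $K$, as provided by (P2), and change $d_w$. By the claim, the new group is $\langle\gamma,\beta\rangle$ with $\beta\notin C_w$. By Lemma \ref{lem:local}(2), $\beta$ is ramified at $w$ and has even valuation at the root at $w$. Its norm is a square, so it has odd valuation at both of the other roots. Exactly one of those two is a root of the quadratic factor. This proves (2).\epr

\subsubsection*{The twisting prime}

For an odd prime $p$, write $p^*=\pm p$, with the sign chosen so that $p^*\equiv1\pmod4$. Put
$$k_S=\Q(\sqrt{-1},\sqrt p:p\in S),\qquad k_\Sigma=\Q(\sqrt{p^*}:p\in\Sigma).$$
By quadratic reciprocity, a prime $\ell\notin S\cup\Sigma$ is a square at all $v\in S$ if and only if it splits completely in $k_S$. Its square classes at the primes in $\Sigma$ are recorded by its Frobenius in $k_\Sigma$.

\medskip
\pfof{Proposition \ref{prop:prime}} Fix the $d_p$ as in Proposition \ref{prop:switch}. Let $\Omega$ be the Galois number field generated by the roots of $f$ and the square roots of all conjugates of $\gamma_A$ and $\gamma_B$. It is unramified outside $S$.

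There is an element $\rho\in\Gal(\Omega/\Q)$ of $3$-power order that permutes cyclically the roots of whichever of $g_A,g_B$ are irreducible. Indeed, a Sylow $3$-subgroup acts non-trivially on the roots of each irreducible cubic, and no group is the union of two proper subgroups. The element $\rho$ is trivial on every Galois subextension of $2$-power degree. In particular it is trivial on $\Omega\cap k_S$. For a block with reducible $g$, it also fixes the roots of $g$ and the square roots of the conjugates of $\gamma$.

Every non-trivial subfield of $k_\Sigma$ is ramified outside $S$, so $k_\Sigma$ is linearly disjoint from $\Omega k_S$. Hence there is a $\sigma\in\Gal(\overline\Q/\Q)$ which induces $\rho$ on $\Omega$, is trivial on $k_S$, and acts on $k_\Sigma$ as prescribed by the $d_p$.

Suppose a block has $L=\Q\times K$ with $K$ a field, and let $\beta,w$ be as in Proposition \ref{prop:switch}(2). Let $K_\beta$ be the Galois number field obtained from $K$ by adjoining square roots of $\beta_K$ and of its conjugate. We arrange that $\sigma$ is non-trivial on $K_\beta$, as follows.

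Let $\iota$ be an element of an inertia group above $w$ with $\iota(\sqrt w)=-\sqrt w$. Let $\tau\in\Gal(\overline\Q/\Q)$ be non-trivial on $K$. Then $\iota$ fixes $K$ and negates exactly one of the two square roots, while $\tau\iota\tau^{-1}$ negates exactly the other. So the commutator $\kappa=\iota\tau\iota^{-1}\tau^{-1}$ is non-trivial on $K_\beta$. It is trivial on abelian extensions of $\Q$, and on Galois extensions unramified at $w$. The latter include $\Omega$. They also include the field $K_\beta$ of the other block, if there is one, since the condition for that block at $w$ is $U_w$. Replacing $\sigma$ by $\sigma\kappa$ if necessary, we obtain the required property without disturbing any other. We do this for each block of this type.

By Chebotarev's theorem, there is a prime $\ell\notin S\cup\Sigma$ whose Frobenius is conjugate to $\sigma$ in the compositum of all these fields. It is a square at each $v\in S$ and has class $d_p$ at each $p\in\Sigma$. So for each block, $\Sel=\Sel_2(E(\ell z))$ and $\cL$ are defined by the same conditions away from $\ell$. Their conditions at $\ell$ are $W_\ell(\ell z)$ and $U_\ell$, which meet trivially by Lemma \ref{lem:local}(4).

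Let $\loc$ denote localization at $\ell$. Its kernels on $\Sel$ and on $\cL$ are the same group $\cL_0$. Put $t=\dim U_\ell=\frac12\dim H(\Q_\ell)$. By \eqref{eq:PT} with $C=0$, the groups $\loc\Sel$ and $\loc\cL$ lie in a common subspace of dimension $t$. They meet trivially, so
$$\dim\Sel\leq\dim\cL_0+t-\dim\loc\cL .$$
There are three cases.
\begin{itemize}
\item If $L$ is a field, then $\ell$ is inert in $L$ and $t=0$. So $\cL_0=\langle\gamma\rangle$ and $\dim\Sel\leq1$.
\item If $L=\Q^3$, then $t=2$ and $\loc\gamma$ is trivial. So $\cL_0=\langle\gamma\rangle$ and $\dim\Sel\leq3$.
\item If $L=\Q\times K$, then $\ell$ splits in $K$ and $t=2$. Here $\loc\gamma$ is trivial and $\loc\beta$ is not. So $\cL_0=\langle\gamma\rangle$ and $\dim\Sel\leq2$.
\end{itemize}
In these cases $E(\ell z)(\Q)[2]$ has dimension $0$, $2$ and $1$ respectively. In each case $\gamma\in\cL_0\subset\Sel$.\epr

\section{Pencil with Two Cubic Factorizations}\label{sec:two}

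We now prove Theorem \ref{thm:main}. Write $f=(x-\theta_1)(x-\theta_2)g_1g_2$ with $g_1,g_2$ quadratic. From here on, $\theta_1$ and $\theta_2$ denote these two rational roots. The factorization gives four blocks, and $X$ has the equation
$$x_1^2\varepsilon_1+x_2^2\varepsilon_2+\Psi_1(y_1)+\Psi_2(y_2)=0 .$$
Here $\varepsilon_i=\delta_i\cdot(1,\theta_i)\in\Q^2$, and $\Psi_i$ is the pair of binary forms attached to $g_i$. We assume that $X$ is everywhere locally soluble. By Theorem \ref{thm:WA}, it is enough to find one rational point.

Let $S$ be a finite set of places containing $2$ and $\infty$. We assume that, outside $S$, the roots of $f$ are integral, their differences are units, and the elements $\delta$ of the four blocks are units. Let $\Omega_0$ be the field generated over $k_S$ by the roots of $f$, the square roots of their differences, and the square roots of all conjugates of these four $\delta$'s. It is Galois over $\Q$ and unramified outside $S$.

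When a linear block and a quadratic block are merged into one block of dimension $3$, their $\delta$'s are multiplied by differences of roots. So $S$ meets the requirements of Section \ref{sec:cubic} for both groupings of the four blocks. Moreover, all conjugates of the resulting classes $\gamma$ are squares in $\Omega_0$.

For a prime $p\notin S$, consider the two twists
\begin{align*}
X':&\quad px_1^2\varepsilon_1+x_2^2\varepsilon_2+p\Psi_1(y_1)+\Psi_2(y_2)=0,\\
X'':&\quad px_1^2\varepsilon_1+px_2^2\varepsilon_2+\Psi_1(y_1)+\Psi_2(y_2)=0 .
\end{align*}
Both are smooth, with the same polynomial $f$. Theorem \ref{thm:main} follows at once from the next three propositions.

\begin{proposition}\label{prop:start}
There is a prime $p\notin S$, split completely in $\Omega_0$, such that $X''(\Q)\neq\emptyset$.
\end{proposition}

\begin{proposition}\label{prop:first}
If $p\notin S$ splits completely in $\Omega_0$ and $X''(\Q)\neq\emptyset$, then $X'(\Q)\neq\emptyset$.
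\end{proposition}

\begin{proposition}\label{prop:second}
If $p\notin S$ splits completely in $\Omega_0$ and $X'(\Q)\neq\emptyset$, then $X(\Q)\neq\emptyset$.
\end{proposition}

Such a prime $p$ is a square at every $v\in S$, because $k_S\subset\Omega_0$. We will also use the following fact.

\begin{lemma}\label{lem:binary}
Let $p\notin S$ split completely in $\Omega_0$ and let $z\in\Q_p^2$. Suppose $z(\theta)$ is a non-zero square for each root $\theta\in\Q_p$ of $g_1g_2$. Then $z$ and $-z$ are values of both $\Psi_1$ and $\Psi_2$ over $\Q_p$.
\end{lemma}

\bpr Consider a block of dimension $2$, and let $\bar\theta$ be the conjugate of $\theta$. By \eqref{eq:block} and Euler's identity, $\Psi(y)=z$ if and only if $\delta y^2=z(\bar\theta)$. Both $-1$ and the components of $\delta$ are squares in $\Q_p$.\epr

\subsection{A twist with a rational point}

We group the blocks of $X$ as
$$\Phi_A=x_1^2\varepsilon_1+\Psi_2,\qquad\Phi_B=-x_2^2\varepsilon_2-\Psi_1,$$
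and those of $X''$ as
$$\Phi_{A''}=px_1^2\varepsilon_1+\Psi_2,\qquad\Phi_{B''}=-px_2^2\varepsilon_2-\Psi_1 .$$
Recall that $\gamma=\delta\Nm(\delta)$. In passing from $X$ to $X''$, the components of $\gamma$ at $\theta_1,\theta_2$ are therefore unchanged, and those at the roots of $g_1g_2$ are multiplied by $p$.

\medskip
\pfof{Proposition \ref{prop:start}} We first choose a pair $z$ and then the prime $p$.

The function $f(\Phi_A(u))$ does not vanish identically on $X$, and $X(\Q_v)$ is Zariski dense in $X$. So for each $v\in S$ there is a $z_v\in\Q_v^2$ with $f(z_v)\neq0$ such that $Y_A(z_v)$ and $Y_B(z_v)$ have $\Q_v$-points.

The map $z\mapsto(z(\theta_1),z(\theta_2))$ is invertible over the ring of $S$-integers. For $j=1,2$, let $s_j$ be the $S$-unit that has the same valuation as $z_v(\theta_j)$ at each finite $v\in S$ and the same sign as $z_\infty(\theta_j)$. By the prime number theorem in arithmetic progressions, there are distinct primes $p_1,p_2\notin S$ in prescribed invertible residue classes whose ratio is as close as we like to a prescribed positive number. We can therefore choose them so that the pair $z$ defined by
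$$z(\theta_1)=s_1p_1,\qquad z(\theta_2)=s_2p_2$$
is close to $z_v$ at each finite $v\in S$, and has a positive multiple close to $z_\infty$. Then $f(z)\neq0$, and $z$ satisfies (A1) for $(A,B)$. Since $p_1\neq p_2$, it is primitive outside $S$.

The only switch with root $\theta_j$ is $p_j$. So Lemma \ref{lem:recip} gives
\begin{equation}\label{eq:lin}
\chi_{p_1}=\chi_{p_2}=1 .
\end{equation}
Let $\mathcal W$ be the set of all other switches of $A$ and $B$. It is the disjoint union of the sets $\mathcal W_F$ of switches belonging to $F$, where $F$ runs over the field factors of $\Q[x]/g_1g_2$. Lemma \ref{lem:recip} also gives
\begin{equation}\label{eq:quad}
\prod_{w\in\mathcal W_F}\chi_w=1\qquad\text{for each }F .
\end{equation}

Let $\Omega_1$ be the Galois number field obtained from $\Omega_0$ by adjoining $\sqrt{z(\theta)}$ for the four roots $\theta$ of $g_1g_2$. We claim that there are infinitely many primes $p$ such that
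\begin{equation}\label{eq:p}
p\text{ splits completely in }\Omega_1\quad\text{and}\quad\Big(\frac pw\Big)=\chi_w\text{ for all }w\in\mathcal W .
\end{equation}
The second condition prescribes the Frobenius of $p$ in $\Q(\sqrt{w^*}:w\in\mathcal W)$. By Chebotarev's theorem, it suffices to show that $\prod_{w\in I}\chi_w=1$ whenever $I\subset\mathcal W$ and $m=\prod_{w\in I}w^*$ is a square in $\Omega_1$.

By Kummer theory, there is a set $J$ of roots of $g_1g_2$ such that $m\prod_{\theta\in J}z(\theta)$ is a square in $\Omega_0$. Let $w\in\mathcal W_F$, and let $\theta\in\Omega_0$ be any root of the factor defining $F$. The prime $w$ is unramified in $\Omega_0$. By Galois conjugation, some prime of $\Omega_0$ above $w$ divides $z(\theta)$ to odd order, and it divides $z(\theta')$ for no other root $\theta'$. Taking valuations at this prime shows that $w\in I$ if and only if $\theta\in J$. So $I$ is a union of sets $\mathcal W_F$, and the claim follows from \eqref{eq:quad}.

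Choose $p\notin S$ satisfying \eqref{eq:p} and not dividing $f(z)$. We check that $z$ is $(S\cup\{p\})$-admissible for $(A'',B'')$.

At $v\in S$ the prime $p$ is a square, so $A''\cong A$ and $B''\cong B$ over $\Q_v$. Hence (A1) holds there. At $p$, Lemma \ref{lem:binary} shows that $z$ is a value of $\Psi_2$ and of $-\Psi_1$, so (A1) holds at $p$ too. The switches for $(A'',B'')$ are $p_1$, $p_2$ and the primes in $\mathcal W$. The new characters of $\gamma$ are $\chi_{p_j}$ at $p_j$ and $\chi_w\cdot(\frac pw)$ at $w\in\mathcal W$. They are all $1$, by \eqref{eq:lin} and \eqref{eq:p}. This gives (A2). Condition (A3) is empty, as $z$ is primitive outside $S$.

Theorem \ref{thm:admissible} now gives a rational point on $X''$.\epr

\subsection{Removing the twist}

\subsubsection*{Reduction from $X''$ to $X'$}

\pfof{Proposition \ref{prop:first}} Put $\Phi_{B'}=p\Phi_{B''}$. After rescaling $x_2$ by $p$, the variety $X'$ is given by $\Phi_{A''}(u)=\Phi_{B'}(u')$.

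We first construct a suitable point over $\Q_p$. Let $y\in\Q_p^2$ be small and general, and put
$$z_p=\varepsilon_1+p^{-1}\Psi_2(y).$$
For each root $\theta\neq\theta_1$ of $f$, the number $z_p(\theta)$ is close to $\varepsilon_1(\theta)=\delta_1(\theta_1-\theta)$, which is a non-zero square in $\Q_p$. Also $z_p(\theta_1)\neq0$, since $y$ is general. So $f(z_p)\neq0$. By Lemma \ref{lem:binary}, $z_p$ is a value of $\Psi_2$ and of $-\Psi_1$. It is therefore the common value of $\Phi_{A''}$ and $\Phi_{B''}$ at a $\Q_p$-point of $X''$. In addition,
$$pz_p=\Phi_{A''}(1,y),$$
so $Y_{A''}(pz_p)$ has a $\Q_p$-point.

By Theorem \ref{thm:WA}, there is a rational solution of $\Phi_{A''}(u)=\Phi_{B''}(u')$ whose common value $z$ is close to $z_p$ in $\Q_p^2$. We check that $pz$ is $(S\cup\{p\})$-admissible for $(A'',B')$. The curves $Y_{B'}(pz)$ and $Y_{A''}(z)$ have rational points. Hence $Y_{A''}(pz)$ is soluble at each $v\in S$, where $p$ is a square. It is soluble at $p$ because $pz$ is close to $pz_p$. This gives (A1). At all other primes $p$ is a unit, and Lemma \ref{lem:units} gives (A2) and (A3).

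Theorem \ref{thm:admissible} now gives a rational point on $X'$.\epr

\subsubsection*{Reduction from $X'$ to $X$}

\pfof{Proposition \ref{prop:second}} Here we use the other grouping,
$$\Phi_{A_0}=x_1^2\varepsilon_1+\Psi_1,\qquad\Phi_{B_0}=-x_2^2\varepsilon_2-\Psi_2 .$$
Then $X$ is given by $\Phi_{A_0}(u)=\Phi_{B_0}(u')$, and $X'$ by $p\Phi_{A_0}(u)=\Phi_{B_0}(u')$. By Theorem \ref{thm:WA}, $X'(\Q)$ is Zariski dense in $X'$. Choose a rational point for which $z=\Phi_{B_0}(u')$ satisfies $f(z)\neq0$. Then $Y_{A_0}(z/p)$ and $Y_{B_0}(z)$ have rational points.

We check that $z$ is $S$-admissible for $(A_0,B_0)$. Condition (A1) holds because $p$ is a square at each $v\in S$. Condition (A2) holds because both conics have rational points. Condition (A3) holds at primes other than $p$ by Lemma \ref{lem:units}. It holds at $p$ because $p$ splits completely in $\Omega_0$ and is therefore neutral.

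Theorem \ref{thm:admissible} now gives a rational point on $X$. This completes the proof of Theorem \ref{thm:main}.\epr

\subsubsection{Example: diagonal pencil}

\begin{example}
Consider the system in Corollary \ref{cor:diag}. After a change of basis of the pencil we may assume that every $a_i$ is non-zero. Then $f=\prod(x-b_i/a_i)$ has distinct rational roots. For $N=6$ the corollary is therefore a case of Theorem \ref{thm:main}. For $N\geq7$ it follows from \cite{Wei,HB,CTSSD}.

For the block with variables $x_1,x_2,x_3$, one finds
$$\gamma_i=-(a_ib_j-a_jb_i)(a_ib_l-a_lb_i),\qquad\{i,j,l\}=\{1,2,3\},$$
modulo squares. The proof allows arbitrary multiplicative relations among these classes and those of the second block.
\end{example}

\subsubsection{Example: five variables}

\begin{example}
Birch and Swinnerton-Dyer \cite{BSD} showed that the smooth surface
$$uv=x^2-5y^2,\qquad(u+v)(u+2v)=x^2-5z^2$$
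has points over every completion of $\Q$ but no rational point. Its blocks have dimensions $2,1,1,1$. So Theorem \ref{thm:main} becomes false if one variable is removed.
\end{example}

\begin{remark}
If $f$ has an irreducible cubic factor, Theorem \ref{thm:admissible} still reduces the Hasse principle for $X$ to the existence of an admissible pair. In that case there is no second cubic factorization, and the argument of this section does not supply the pair. If $f$ has no cubic factor, the fibration in Kummer surfaces used here is not defined over $\Q$.
\end{remark}

\end{document}
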